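\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\pa{\partial}
\def\eps{\varepsilon}
\def\cJ{\mathcal J}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cM{\mathcal M}
\def\cX{\mathcal X}
\def\cC{\mathcal C}
\def\tS{\widetilde\Sigma}
\def\argsinh{\operatorname{argsinh}}
\def\sgn{\operatorname{sgn}}
\def\Re{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Stability of self-similar hydraulic fractures\\ for every toughness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the free boundary problem for the fractional thin film equation
that describes a plane fluid-driven crack. We prove that its self-similar
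solutions are nonlinearly asymptotically stable for every toughness
$K\ge0$ and every mobility exponent $n\in(2,4)$. This covers the physical
case of a cubic mobility and a constant injection rate. The perturbations
need not be symmetric. When fluid is injected, the distance between the
tips of the crack and those of the self-similar solution tends to zero in
the original variables. For $K=0$ we also prove that the perturbed
solutions obey the viscous tip law, with exponent $2/3$ when $n=3$.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The model}

The opening $u(t,x)\ge0$ of a plane crack, driven through an elastic solid
by a viscous fluid injected at $x=0$ at the rate $h(t)$, satisfies
\begin{equation}\label{eq:ftf}
\pa_tu-\pa_x(u^n\pa_x\Lambda u)=h(t)\delta_0
\quad\text{in }\{u(t,\cdot)>0\}=(\ell_-(t),\ell_+(t)).
\end{equation}
Here $\Lambda=(-\Delta)^{1/2}$ on $\R$, the pressure is $\Lambda u$, and
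the fluid velocity is $-u^{n-1}\pa_x\Lambda u$. At the tips, the flux
vanishes and the opening is prescribed by the toughness $K\ge0$ of the
rock:
\begin{equation}\label{eq:bc}
u^n\pa_x\Lambda u\to0,\qquad
u=K|x-\ell_\pm|^{1/2}+o(|x-\ell_\pm|^{1/2}),
\end{equation}
as $x\to\ell_\pm(t)$ from inside the crack. For $n=3$ this is the KGD
model of Khristianovich, Zheltov, Geertsma and de Klerk. We refer to
\cite{det,im2} for its derivation.

The theory of this model is built on its self-similar solutions. They were
introduced by Spence and Sharp \cite{ss}, they predict that a crack fed at
a constant rate grows like $t^{2/3}$, and they serve as benchmarks for
numerical codes. Imbert and Mellet \cite{im2} proved their existence for
$n\in[1,4)$, with injection when $K>0$ and without injection when $K=0$.
These solutions describe actual cracks only if they attract other
solutions, and this is the question addressed here. There is numerical
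evidence for attraction \cite{pu}. On the other hand, Tann\'e, Bourdin and
Yoshioka \cite{tby} showed that a crack typically grows asymmetrically
when the viscosity is neglected.

The rigorous literature on the evolution problem mostly concerns weak
solutions of the equation posed without the conditions \eqref{eq:bc}; see
\cite{im1,tar} for existence and \cite{dlst,st} for finite speed of
propagation when $n<2$. The long time behavior has been studied for $n=1$,
where the profile is explicit and the rescaled equation is a gradient flow
\cite{sv,dv}. We know of no stability result, even a linear one, for the
self-similar solutions of the KGD model.

For the classical thin film equation with linear mobility, convergence to
self-similarity is proved in \cite{ct,gnann,seis}, and traveling waves for
other mobilities are treated in \cite{ggko,gw}. The work closest to ours
is that of Gnann and Ibrahim \cite{gi}. They prove the stability of a
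non-explicit profile, for linear mobility and with gravity, by showing
that the Hessian of the energy in mass coordinates is positive. In their
setting this Hessian is the whole linearized operator. In ours, the
Hessian is nonlocal, and the linearized operator also contains a transport
term which is not small. When $K=0$, this term has the same scaling at the
tips as the term of third order.

\subsection{Main results}

Throughout the paper $2<n<4$. We consider self-similar solutions
\begin{equation}\label{eq:ss}
t^{\gamma-\beta}U(t^{-\beta}x),\qquad \beta=\frac{1+n\gamma}{n+3},\qquad
h(t)=\gamma m\,t^{\gamma-1},\qquad m=\int U,
\end{equation}
in the following two cases:
\begin{equation}\label{eq:cases}
K>0\ \text{ and }\ \gamma=\tfrac3{6-n},\qquad\text{or}\qquad
K=0\ \text{ and }\ 0\le\gamma\le\tfrac3{6-n}.
\end{equation}
Thus $\gamma\le\frac32\beta$, with equality if $K>0$, as \eqref{eq:bc}
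requires. Both families of \cite{im2} are included. The case $n=3$,
$\gamma=1$, $\beta=\frac23$ is that of a constant injection rate.

Thanks to the scaling $u\mapsto a^{3/n}u(t,x/a)$, we may assume that $U$
is supported in $[-1,1]$. We set
\[
d(x)=1-x^2,\qquad \Gamma(x)=\frac{\sgn x}{U(x)}\int_{|x|}^1U,\qquad
V=\beta x+\gamma\Gamma .
\]
The equation for $U$ is $-U^{n-1}(\Lambda U)'=V$. As in \cite{im2} we use
its integral form. A \emph{profile} is a continuous even function,
positive in $(-1,1)$ and zero elsewhere, such that
\begin{equation}\label{eq:profile}
U(x)=\frac K{\sqrt2}\sqrt{d(x)}+2\int_0^1g(x,z)V(z)U(z)^{1-n}\,dz ,
\end{equation}
where $g$ is the Green function of \cite{im2}, recalled in
Subsection~\ref{sec:profiles}. Up to scaling, profiles exist for all
$(K,\gamma)$ in \eqref{eq:cases} and all $m>0$. This follows from a minor
variant of the argument of \cite{im2}; see Appendix~\ref{app:exist}.

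We now define the distance to a profile. Let
\[
\mu=\begin{cases}1/2&\text{if }K>0,\\ 2/n&\text{if }K=0,\end{cases}
\qquad\qquad b=2-n\mu\in[0,1).
\]
Functions on $(-1,1)$ are also viewed as functions of $s\in\R$ through
$x=\tanh s$. A prime always denotes $\pa_x=d^{-1}\pa_s$. For
$j\in\mathbb Z$, let $d_j=\cosh^{-2}j$, and let $|f|_{k,j}$ be the norm of
$f$ in $H^k(j-1,j+1)$ with respect to $s$. We put
\[
\|f\|_{M^k_\nu}=\sup_j d_j^{-\nu}|f|_{k,j},\qquad
\|f\|_{H^k_\nu}^2=\sum_j d_j^{-2\nu}|f|_{k,j}^2 .
\]
For instance, $f\in M^2_b$ if $|f|+d|f'|+d^2|f''|\le Cd^b$. Fix an even
$\chi\in C_c^\infty(-\frac12,\frac12)$ with $0\le\chi\le1$ and $\chi=1$ on
$[-\frac14,\frac14]$. If $w\ge0$ is continuous and $\{w>0\}=(a_-,a_+)$, we
set $\Psi(x)=x+(1-\chi(x))(a_\pm\mp1)$ for $\pm x\ge0$, and
\[
[w]=|a_+-1|+|a_-+1|+\Big\|\frac{w\circ\Psi}{U}-1\Big\|_{M^2_b}.
\]
This quantity measures the displacement of the tips and the relative error
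in the opening.

By a \emph{solution} on $[1,T)$ we mean a continuous $u\ge0$ with the
following properties. For each $t$, $\{u(t,\cdot)>0\}$ is a bounded
interval containing $0$, on which $u(t,\cdot)\in H^2_{loc}$, and
$\int u(t,\cdot)=mt^\gamma$. For $t>1$, \eqref{eq:bc} holds, the function
$\int_{-\infty}^xu$ is $C^1$ in $\{u>0\}$, and \eqref{eq:ftf} holds in the
integrated form
\begin{equation}\label{eq:int}
\pa_t\int_{-\infty}^xu=u^n\pa_x\Lambda u+h(t)\mathbf 1_{x>0}
\quad\text{for a.e. }x\in(\ell_-(t),\ell_+(t)).
\end{equation}
We write $w(t,x)=t^{\beta-\gamma}u(t,t^\beta x)$ for the rescaled
solution.

\begin{theorem}\label{thm:main}
Let $n\in(2,4)$, let $(K,\gamma)$ satisfy \eqref{eq:cases}, let $U$ be any
profile, and let $h$ be as in \eqref{eq:ss}. There are
$\eps_0,\eps_1,\delta,C>0$ such that the following holds for every $u_0$
with $\int u_0=m$ and $\eps:=[u_0]\le\eps_0$.
\begin{itemize}
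\item[\upshape(i)] Problem \eqref{eq:ftf}--\eqref{eq:bc} has a solution on
$[1,\infty)$ with $u(1,\cdot)=u_0$ and $\sup_t[w(t)]\le\eps_1$. It is the
only such solution on any interval $[1,T)$.
\item[\upshape(ii)] If $\gamma>0$, then
\[
[w(t)]\le C\eps\,t^{-\beta-\delta},\qquad
|\ell_\pm(t)\mp t^\beta|\le C\eps\,t^{-\delta}.
\]
If $\gamma=0$, there is $x_\infty\in\R$ such that
\[
[w(t)]\le C\eps\,t^{-\beta},\qquad
|\ell_\pm(t)\mp t^\beta-x_\infty|\le C\eps\,t^{-\delta}.
\]
\item[\upshape(iii)] For $t>1$, the functions $\ell_\pm$ are $C^1$,
$\pm\dot\ell_\pm>0$, and the fluid velocity tends to $\dot\ell_\pm(t)$ at
the tips. If $K=0$, then, as $x\to\ell_\pm(t)$ from inside,
\begin{equation}\label{eq:tip}
u(t,x)\sim\Big(\frac{|\dot\ell_\pm(t)|}{c_n}\Big)^{\frac1n}
|x-\ell_\pm(t)|^{\frac2n},\qquad
c_n=\frac2n\Big(1-\frac2n\Big)\Big|\cot\frac{2\pi}n\Big| .
\end{equation}
\end{itemize}
\end{theorem}

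\begin{remark}
1. For a constant injection rate, the condition $\int u_0=m$ only fixes
the origin of time. One starts at the time $t_0=m^{-1}\int u_0$, and the
self-similar scaling reduces $t_0$ to $1$.

2. The crack has length of order $t^\beta$, yet for $\gamma>0$ the error
on the position of each tip tends to zero. In particular a slightly
asymmetric crack recenters itself on the injection point, however large
$K$ is. For $\gamma=0$, translations of \eqref{eq:ss} show that the rate
$t^{-\beta}$ is optimal.

3. Both tips advance at all times, so the solutions respect the
irreversibility of fracture. For $n=3$, \eqref{eq:tip} reads
$u\sim(\frac{9\sqrt3}2|\dot\ell_\pm|)^{1/3}|x-\ell_\pm|^{2/3}$. This is
the viscous tip law obtained formally in \cite{ss,desroches}. To our
knowledge, neither this law nor well-posedness had been proved for
$K=0$, $n=3$ and solutions that are not self-similar.

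4. The theorem is local, and the constants depend on $U$. We make no claim
about large perturbations, or about $n\le2$.
\end{remark}

In Section~\ref{sec:prelim} we reduce the theorem to a statement on a
fixed interval and explain the strategy. The linearized operator is
studied in Section~\ref{sec:lin}, which contains the key estimate. The
proof is completed in Section~\ref{sec:main}.

\section{Preliminary}\label{sec:prelim}

The constants in $\lesssim$ and $\asymp$ may depend on $n$, $\gamma$ and
$U$. We set
\[
\omega=U^{n-2},\qquad A=U/\sqrt d,\qquad \kappa=\tfrac12(1-(n-2)\mu).
\]
Since $2<n<4$, we have $\frac12\le\mu<1$, $0<\kappa<\frac12$ and
$2\kappa=b+2\mu-1$. We also write $U_e=\sqrt{d_+}$, and recall the
classical identities
\begin{equation}\label{eq:cheb}
\Lambda U_e=1,\quad\Lambda(xU_e)=2x,\quad
\Lambda(x^2U_e)=3x^2-\tfrac12\quad\text{in }(-1,1).
\end{equation}

\subsection{The profiles}\label{sec:profiles}

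We use the following facts from \cite[Section 3]{im2}. The function $g$ is
even in $x$ and odd in $z$, it satisfies
$|g(x,z)|\le\sqrt{d(x)d(z)}$, and
\begin{equation}\label{eq:g}
\pa_xg(x,z)=-\frac1{2\pi}\argsinh\frac{2xz\sqrt{d(x)d(z)}}{|x^2-z^2|},
\qquad\int_x^1zg(x,z)\,dz\gtrsim d(x)^2 .
\end{equation}
If $f$ is odd and $|f|\le d^a$ with $-\frac32<a<-\frac12$, then
$v=2\int_0^1g(\cdot,z)f(z)\,dz$, extended by zero, satisfies
\begin{equation}\label{eq:IM}
-(\Lambda v)'=f,\qquad |v|\lesssim d^{a+2},\qquad|v'|\lesssim d^{a+1}
\qquad\text{in }(-1,1).
\end{equation}

\begin{lemma}\label{lem:profile}
Every profile has the following properties.
\begin{itemize}
\item[\upshape1)] $A$ is non-increasing on $[0,1)$, $A(1^-)=K/\sqrt2$, and
$U\asymp d^\mu$.
\item[\upshape2)] On $(0,1)$ we have $0\le\Gamma\le\frac\pi4\sqrt d$ and
$\Gamma'\ge-1$.
\item[\upshape3)] $U$ is smooth in $(-1,1)\setminus\{0\}$, and also at $0$
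if $\gamma=0$. For $k\ge1$, $\pa_s^k\log U$ is bounded on $|s|\ge1$. Near
$0$, $U-cx^2\log|x|\in H^3$ for some constant $c$.
\end{itemize}
\end{lemma}

\begin{proof}
For $x,z\in(0,1)$, $g$ is a superposition of ellipses, as in the classical
solution of the pressurized crack problem \cite{sl}:
\[
g(x,z)=\frac z\pi\int_{\max(x,z)}^1
\frac{\sqrt{\rho^2-x^2}}{\rho\sqrt{\rho^2-z^2}}\,d\rho .
\]
Indeed both sides vanish at $x=1$, and the substitution $\rho^{-2}=y$
shows that the $x$-derivative of the right side is given by \eqref{eq:g}.
Since $(\rho^2-x^2)_+/d(x)$ is non-increasing in $x\in[0,1)$, so are
$g/\sqrt d$, $A$ and $U$. Hence $\Gamma'=-1-\Gamma U'/U\ge-1$, and, with
$y^2=x^2+\rho^2$,
\[
\sqrt{d(x)}\,\Gamma(x)\le\int_x^1\sqrt{d(y)}\,dy
\le\int_0^{\sqrt{d(x)}}\sqrt{d(x)-\rho^2}\,d\rho=\frac\pi4d(x).
\]
This proves 2). As in \cite{im2}, monotonicity and \eqref{eq:g} give
$U\gtrsim U^{1-n}d^2$, that is $U\gtrsim d^{2/n}$. By \eqref{eq:IM} with
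$a=\frac2n-2$, the integral in \eqref{eq:profile} is then $O(d^{2/n})$.
This proves 1).

For small $\rho$, the functions $U_\rho(y)=\rho^{-\mu}U(1-\rho y)$ satisfy
$U_\rho\lesssim|y|^\mu$ on $\R$. On $(\frac14,4)$ they satisfy
$U_\rho\asymp1$ and
$\pa_y\Lambda U_\rho=\rho^bV(1-\rho y)U_\rho^{1-n}$. The operator
$\pa_y\Lambda$ is elliptic of order two, and the tails are controlled
because $\mu<1$. Interior regularity and bootstrapping bound all
derivatives of $U_\rho$ on $(\frac12,2)$, uniformly in $\rho$. The same
argument applies wherever $V$ has no jump. Near $0$ it gives
$U\in H^2$. Since $U'(0)=0$, it follows that
$(\Lambda U)'+c'\sgn x\in H^2$ near $0$, for some $c'$. Finally, the image
of $\chi x^2\log|x|$ under $\pa_x\Lambda$ is, near $0$, a nonzero multiple
of $\sgn x$ plus a smooth function.
\end{proof}

\subsection{The stress}

Let $u$ be continuous and compactly supported. At a point $x$ near which
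$u\in H^2$, we define
\begin{align*}
\Sigma[u](x)&=\frac2\pi\lim_{\epsilon\to0}\Big(\frac{u(x)^2}\epsilon-
\iint_{y<x<z,\ z-y>\epsilon}\frac{u(y)u(z)}{(z-y)^3}\,dy\,dz\Big)\\
&=\frac2\pi\int_0^\infty\!\!\int_0^1
\big[u(x)^2-u(x-\theta\rho)u(x+(1-\theta)\rho)\big]\,d\theta\,
\frac{d\rho}{\rho^2}.
\end{align*}
The inner integral is $O(\rho^{3/2})$ because
$\int_0^1(1-2\theta)d\theta=0$. We denote by $\Sigma[u,v]$ the associated
symmetric bilinear form. The quantity $\Sigma$ plays the role of Eshelby's
configurational stress: its derivative is the force $u\,\pa_x\Lambda u$,
and its value at a tip is a multiple of $K^2$.

\begin{lemma}\label{lem:stress}
Where $u\in H^2_{loc}$, we have $\Sigma[u]'=u\,(\Lambda u)'$.
\end{lemma}

\begin{proof}
By mollification we may assume that $u$ is smooth. On the product
$u(x-\theta\rho)u(x+(1-\theta)\rho)$, $\pa_x$ acts as
$-\rho^{-1}\pa_\theta$. Hence
\[
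\Sigma[u]'(x)=\frac2\pi u(x)\int_0^\infty
\big[2\rho u'(x)-u(x+\rho)+u(x-\rho)\big]\frac{d\rho}{\rho^3}.
\]
An integration by parts in $\rho$ turns this into $u\,\Lambda u'$.
\end{proof}

We set $S=\Sigma[U]$. For $y<z$, we denote by $\bar f=\bar f(y,z)$ the
mean of $f$ over $(y,z)$ with respect to $dx$, and we put
\[
\cJ[\Phi](x)=\frac2\pi\lim_{\epsilon\to0}
\iint_{y<x<z,\ z-y>\epsilon}\Phi(x,y,z)\frac{U(y)U(z)}{(z-y)^3}\,dy\,dz .
\]

\begin{lemma}[Change of variables]\label{lem:change}
Let $X$ be increasing and continuous on $[-1,1]$. Let $r=X'>0$ and $q$
belong to $H^2_{loc}(-1,1)$. Let $w$ be continuous, supported in
$X([-1,1])$, with $w(X)\,r=qU$. Then
\begin{equation}\label{eq:change}
\tS:=\Sigma[w]\circ X=q^2r^{-3}S+
\cJ\big[q(x)^2r(x)^{-3}-q(y)q(z)\bar r^{\,-3}\big].
\end{equation}
This holds for any continuous $U$ supported in $[-1,1]$ with
$U\in H^2_{loc}(-1,1)$.
\end{lemma}

\begin{proof}
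We change variables in the definition of $\Sigma[w](X(x))$, truncated at
$r(x)\epsilon$, and use $X(z)-X(y)=\bar r\,(z-y)$. This gives
\eqref{eq:change}, provided that the truncation $X(z)-X(y)>r(x)\epsilon$
can be replaced by $z-y>\epsilon$. With $y=x-\theta\rho$ and
$z=x+(1-\theta)\rho$, the former reads $\rho>\rho_\epsilon(\theta)$, where
\[
\frac1{\rho_\epsilon(\theta)}=\frac1\epsilon+
\frac{r'(x)}{2r(x)}(1-2\theta)+o(1).
\]
The integrand is $(c+o(1))\rho^{-2}d\rho\,d\theta$ as $\rho\to0$, with $c$
independent of $\theta$. So the two truncated integrals differ by $o(1)$.
\end{proof}

We now express $\cJ$ in the variable $s$. Let $y=\tanh s_-$ and
$z=\tanh s_+$, where $s_-=s-\theta\rho$ and $s_+=s+(1-\theta)\rho$. Then
$z-y=\sqrt{d(y)d(z)}\sinh\rho$. If $\Phi=O(z-y)$, the truncation may be
made in $\rho$, and we obtain
\begin{equation}\label{eq:J}
\cJ[\Phi]=\frac2\pi A(s)^2\int_0^\infty\!\!\int_0^1\Phi\,\Theta\,d\theta\,
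\frac{d\rho}{\rho^2},\qquad
\Theta=\frac{A(s_-)A(s_+)}{A(s)^2}\Big(\frac\rho{\sinh\rho}\Big)^3 .
\end{equation}
By Lemma~\ref{lem:profile}, $A\asymp d^{\mu-1/2}$ and $\pa_s\log A$ is
bounded in $C^{1/2}(\R)$. Therefore
\begin{equation}\label{eq:Theta}
\begin{aligned}
&|\Theta-1|\lesssim\rho,\quad|\pa_s\Theta|\lesssim\rho^{1/2}
&&\text{for }\rho\le1,\\
&\Theta+|\pa_s\Theta|\lesssim\rho^3e^{-(4-2\mu)\rho}\lesssim e^{-2\rho}
&&\text{for }\rho\ge1 .
\end{aligned}
\end{equation}
By Lemma~\ref{lem:stress} and \eqref{eq:cheb}, $\Sigma[U_e]$ is a constant
$S_e$ in $(-1,1)$. Evaluating it at $x=0$, where $U_e$ is maximal, we see
that $S_e>0$.

\begin{lemma}[The stress of the profile]\label{lem:S}
We have
\begin{equation}\label{eq:S}
S(x)=\tfrac12S_eK^2+\int_{|x|}^1\frac V\omega\,dy,\qquad
S\asymp A^2\asymp d^{2\mu-1},\qquad|\pa_sS|\lesssim S .
\end{equation}
Moreover, there is $\sigma\in(0,1)$ such that
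\begin{equation}\label{eq:pointwise}
\tfrac14n^2\gamma^2\Gamma^2\le(1-\sigma)\,\tfrac32(n-1)\beta\,\omega S
\qquad\text{in }(-1,1).
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:stress} gives $S'=-V/\omega$. We apply \eqref{eq:change}
with $U_e$ in place of $U$, $q=A$ and $r=1$:
\begin{equation}\label{eq:SA}
\frac S{A^2}=S_e+\frac2\pi\int_0^\infty\!\!\int_0^1
\Big[\Big(\frac\rho{\sinh\rho}\Big)^3-\Theta\Big]d\theta\,
\frac{d\rho}{\rho^2}.
\end{equation}
The inner integral is $O(\min(\rho^{3/2},1))$, uniformly in $s$. If $K=0$,
it follows that $S(\pm1)=0$. If $K>0$, then $A$ has a positive limit, and
$S/A^2\to S_e$ by dominated convergence. This gives \eqref{eq:S}.

For $0<x<y<1$ we have $U(x)/U(y)\ge(d(x)/d(y))^{1/2}\ge1$. With
Lemma~\ref{lem:profile}-2) we get
\begin{align*}
\omega S(x)&\ge\beta\int_x^1y\Big(\frac{d(x)}{d(y)}\Big)^{\frac{n-2}2}dy
-\gamma\int_x^1\Gamma\Gamma'\,dy\\
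&=\frac{\beta d}{4-n}+\frac\gamma2\Gamma^2
\ge\Big(\frac{16\beta}{\pi^2(4-n)}+\frac\gamma2\Big)\Gamma^2 .
\end{align*}
Since $\beta\ge\frac23\gamma$, this yields
\[
\tfrac32(n-1)\beta\,\omega S\ge
(n-1)\Big(\frac{32}{3\pi^2(4-n)}+\frac12\Big)\gamma^2\Gamma^2 .
\]
Now \eqref{eq:pointwise} follows from $32>3\pi^2$ and
\[
\frac{n^2}{4(n-1)}=1+\frac{(n-2)^2}{4(n-1)}\le1+\frac{n-2}4
\le\frac1{4-n}+\frac12 .\qedhere
\]
\end{proof}

\subsection{Reduction to a fixed interval}

We describe a perturbation of $U$ by a displacement $\xi$ on $(-1,1)$.
Given $\xi$, we define $w_\xi$ by
\begin{equation}\label{eq:chart}
X=x+(1-\chi)\xi,\quad r=X',\quad q=1-\frac{(\chi U\xi)'}U,\qquad
w_\xi(X)\,r=qU,
\end{equation}
and $w_\xi=0$ outside $X((-1,1))$. To first order, $w_\xi=U-(U\xi)'$. Near
the tips these are mass coordinates. Near the injection point they are
Eulerian coordinates, so that the singularity of $U$ at $0$ does not move.
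If $\cM_w(x)=\int_{-\infty}^xw$, then $w=w_\xi$ means
\begin{equation}\label{eq:mass}
\cM_w(x+(1-\chi)\xi)+\chi U\xi=\cM_U(x).
\end{equation}

We work with two pairs of spaces. Let $\zeta=U(0)\chi/U$, and write
$\xi=\xi^0+\xi(0)\zeta$. The spaces $E$ and $F$ are defined by the norms
\[
\|\xi\|_E^2=|\xi(0)|^2+\|(\xi^0)'\|^2_{H^2_{b-\kappa}},\qquad
\|\xi\|_F=|\xi(0)|+\|(\xi^0)'\|_{M^2_b}.
\]
We also set $Y=M^0_0$ and $Z=H^0_{-\kappa}=L^2(\omega^{-1}dx)$, and we
denote by $\langle\cdot,\cdot\rangle$ the inner product of
$L^2(\omega^{-1}dx)$. Then $F\subset E\subset C[-1,1]\subset Y\subset Z$,
and $F\subset C[-1,1]$ is compact. If $\gamma=0$, the constants belong to
$F$. By Lemma~\ref{lem:profile}-3) and the Leibniz rule, multiplication by
$U^{\pm1}$ preserves, near $0$, the $H^3$ functions that vanish at $0$.
Hence
\begin{equation}\label{eq:norms}
\|\xi\|_F\asymp\|((1-\chi)\xi)'\|_{M^2_b}+\|\chi U\xi\|_{H^3},
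\end{equation}
and likewise for $E$, with $H^2_{b-\kappa}$ in place of $M^2_b$. The next
lemma is proved in Appendix~\ref{app:chart}.

\begin{lemma}\label{lem:chart}
If $\|\xi\|_F$ is small, then $\int w_\xi=m$ and
$[w_\xi]\lesssim\|\xi\|_F$. Conversely, if $\int w=m$ and $[w]$ is small,
then \eqref{eq:mass} has a unique solution $\xi$, and
$\|\xi\|_F\lesssim[w]$.
\end{lemma}

With $\tau=\log t$, equation \eqref{eq:int} becomes
\[
\pa_\tau\cM_w+\gamma\cM_w-\beta xw=w^n(\Lambda w)'+\gamma m\mathbf1_{x>0}.
\]
We evaluate this at $X$, differentiate \eqref{eq:mass} in $\tau$, and use
$\cM_U-m\mathbf1_{x>0}=-U\Gamma$ and Lemma~\ref{lem:stress}. Dividing by
$-w(X)$, we find the equivalent equation
\begin{equation}\label{eq:xi}
\Big(1-\chi+\frac{\chi r}q\Big)\pa_\tau\xi+\beta X+
\frac{\gamma r}q(\Gamma+\chi\xi)=-\omega\,q^{n-2}r^{1-n}\,\tS' ,
\end{equation}
where $\tS$ is given by \eqref{eq:change}. The right side is the rescaled
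fluid velocity $-w^{n-1}(\Lambda w)'$ at the point $X$. We write
\eqref{eq:xi} as $\pa_\tau\xi=\cG(\xi)$, and note that $\cG(0)=0$.
Theorem~\ref{thm:main} will be deduced from the following statement.

\begin{proposition}\label{prop:main}
There is $\delta>0$ such that, for $\xi_0$ small in $F$, equation
\eqref{eq:xi} has a solution with initial value $\xi_0$,
\[
\xi\in C([0,\infty);Y)\cap C((0,\infty);F)\cap C^1((0,\infty);C[-1,1]),
\]
which satisfies
\[
\|\xi(\tau)-x_\infty e^{-\beta\tau}\|_F\lesssim
e^{-(\beta+\delta)\tau}\|\xi_0\|_F .
\]
Here $x_\infty=0$ if $\gamma>0$, and $|x_\infty|\lesssim\|\xi_0\|_F$ if
$\gamma=0$. Two solutions in $W^{1,\infty}(0,T;Z)$ that have the same
initial value and stay in a fixed small ball of $F$ coincide.
\end{proposition}

\subsection{General strategy}

Linearizing \eqref{eq:change} at $r=1+\eta$, $q=1$, gives
$\tS\approx S-3B\eta$, where
\[
B\eta=S\eta+\cD\eta,\qquad\cD\eta=\cJ[\eta(x)-\bar\eta].
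\]
We will see that the linearization of \eqref{eq:xi} is
$\pa_\tau\xi+\beta\xi+L\xi=0$, with
\begin{equation}\label{eq:L}
L\xi=L_0\xi+W\xi',\qquad L_0\xi=-3\omega(B\xi')',\qquad
W=(n-1)\beta x+n\gamma\Gamma .
\end{equation}
Here the derivative of $B\xi'$ is taken separately on $(-1,0)$ and
$(0,1)$.

Although the equation has no comparison principle, $B$ is a symmetric
operator of order one with a positive jump kernel, and it does satisfy a
maximum principle. The operator $L_0$ is symmetric and nonnegative. Apart
from a contribution of the injection point, it is the Hessian of the
elastic energy in mass coordinates. Its positivity is the nonlocal
counterpart of the computation in \cite{gi}. The comparison of $\eta$ with
its means $\bar\eta$ recalls the use of Jensen's inequality by Calvez and
Carrillo \cite{cc}.

The main point is that $\langle L\xi,L_0\xi\rangle$ controls
$\|L_0\xi\|_Z^2$ for every profile (Proposition~\ref{prop:coercive}). The
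part $x\xi'$ of the transport term has a favorable sign, because the
$H^{1/2}$ seminorm is dilation invariant and $U$ is decreasing. The part
$\Gamma\xi'$, which comes from the injection, is absorbed thanks to
\eqref{eq:pointwise}. This gives resolvent estimates in $Z$. When $K=0$
the norm of $E$ does not control $\|\xi'\|_\infty$, so this is not enough
for the nonlinear problem. We therefore transfer the estimates to the pair
$(F,Y)$. This uses the maximum principle, together with the fact that
$W/V$ equals $n-1<3$ at the tips.

\section{Properties of the linearized operator}\label{sec:lin}

In this section $\cX^k$ stands for $M^k_\nu$ or $H^k_\nu$, with $|\nu|<1$.
We write $\langle f\rangle_{k,j}=\sum_ie^{-2|i-j|}|f|_{k,i}$. Since
$d_j\asymp e^{-2|j|}$, replacing $|f|_{k,j}$ by $\langle f\rangle_{k,j}$
gives an equivalent norm on $\cX^k$. Since
$\omega S/d\asymp d^{-b}$, we also have
\begin{equation}\label{eq:omega}
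f\mapsto\omega(Sf)'\quad\text{is bounded from $M^1_b$ to $Y$ and from
$H^1_{b-\kappa}$ to $Z$.}
\end{equation}

\subsection{Linearization}

Let $\Lambda_0f(s)=\mathrm{P.V.}\int(f(s)-f(s+c))k_0(c)\,dc$, where
\[
k_0(c)=\frac2\pi\int_{|c|}^1\frac{\rho-|c|}{\rho^4}\,d\rho
=\frac1{3\pi c^2}+O(1)\quad\text{for }|c|<1,
\]
and $k_0=0$ otherwise. Thus $\Lambda_0$ differs from
$\frac13(-\pa_s^2)^{1/2}$ by a convolution with a finite measure. We also
set $\cD_1\eta=\cJ[\eta(x)-\frac12(\eta(y)+\eta(z))]$.

\begin{lemma}\label{lem:structure}
We have
\begin{equation}\label{eq:rem}
|A^{-2}\cD\eta-\Lambda_0\eta|_{1,j}\lesssim\langle\eta\rangle_{7/4,j}.
\end{equation}
The operators $S^{-1}B$ and $S^{-1}\cD_1$ are bounded from $\cX^2$ to
$\cX^1$. Let $\psi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$, and let $\psi_i(s)=\psi(|s|-i)$, $i\ge0$. Then
\begin{equation}\label{eq:comm}
|S^{-1}[B,\psi_i]\eta|_{1,j}\lesssim
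e^{-2||j|-i|}\sum_ke^{-2||k|-i|}|\eta|_{7/4,k}.
\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{eq:J}, and differentiate in $s$ at fixed $(\theta,\rho)$. In
the variable $s$, $\bar\eta$ is the mean of $\eta$ over $(s_-,s_+)$ with
weight $d$, and $\log d$ has bounded derivatives. By \eqref{eq:Theta}, the
contribution of $\rho\ge1$ and its $s$-derivative are bounded by
\[
C\int_1^\infty e^{-2\rho}\|\eta\|_{C^1(s-\rho,s+\rho)}\,d\rho
\lesssim\langle\eta\rangle_{7/4,j}\qquad\text{for }|s-j|<1 .
\]
For $\rho\le1$, let $\eta^\flat$ be the unweighted mean, and let $N$ be
the norm of $\eta$ in $C^{1,1/4}(s-1,s+1)$, which is controlled by its
$H^{7/4}$ norm. If $\Delta$ denotes $\bar\eta-\eta(s)$ or
$\eta(s_\pm)-\eta(s)$, then
\begin{equation}\label{eq:Delta}
|\Delta|\lesssim N\rho,\qquad|\pa_s\Delta|\lesssim N\rho^{1/4}.
\end{equation}
The normalized weight is $1+O(\rho)$, with $s$-derivative $O(\rho)$. So
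$\bar\eta-\eta^\flat$ and its $s$-derivative are $O(N\rho^{5/4})$. By
\eqref{eq:Theta}, the same bound holds for
$(\eta-\bar\eta)\Theta-(\eta-\eta^\flat)$, and it is integrable against
$\rho^{-2}d\rho$. Finally,
$\frac2\pi\int_0^1\int_0^1(\eta-\eta^\flat)\,d\theta\,\rho^{-2}d\rho
=\Lambda_0\eta$. This proves \eqref{eq:rem} and the boundedness of
$S^{-1}B$. The same proof applies to $\cD_1$, with another even kernel of
size $O(c^{-2})$.

For a smooth cutoff $\phi$, the function
\[
[\Lambda_0,\phi]\eta=\eta\Lambda_0\phi-
\int(\phi(s)-\phi(s+c))(\eta(s)-\eta(s+c))k_0(c)\,dc
\]
and its derivative are $O(N)$. This takes care of the part $\rho\le1$ of
$[B,\psi_i]\eta$, which vanishes unless $||s|-i|\le3$. In the part
$\rho\ge1$, the value of $\eta$ at a point $\tilde s$ is multiplied by
$\psi_i(s)-\psi_i(\tilde s)$. This factor and its derivatives vanish
unless $\rho\ge||s|-i|+||\tilde s|-i|-4$. With \eqref{eq:Theta}, this
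gives \eqref{eq:comm}.
\end{proof}

We next record an identity for compactly supported displacements. If
$\xi\in C^1_c(-1,1)$ is $H^3$ near a point $x\neq0$, then at that point
\begin{equation}\label{eq:euler}
3B\xi'=2\Sigma[U,(U\xi)']-\xi S' .
\end{equation}
For smooth $\xi$, this is the derivative at $\epsilon=0$ of
\eqref{eq:change} with $q=1$ and $X=x+\epsilon\xi$. The general case
follows by mollification. Formula \eqref{eq:change} with $r=1$ also gives
$\Sigma[U,U\phi]=S\phi+\cD_1\phi$. Taking $\xi=\zeta$ in
\eqref{eq:euler}, we deduce that $L_0\zeta\in Y$, and that $3B\zeta'$ has
at $0$ the jump
\[
c_*=S'(0^-)-S'(0^+)=\gamma mU(0)^{1-n}\ge0 .
\]
With \eqref{eq:omega}, it follows that $L_0$ and $L$ are bounded from $E$
to $Z$ and from $F$ to $Y$.

\begin{lemma}\label{lem:nonlinear}
The map $\cG$ is analytic from a neighborhood of $0$ in $F$ to $Y$, and
$D\cG(0)=-\beta-L$. Near $0$, the remainder
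$\mathcal N(\xi)=\cG(\xi)+\beta\xi+L\xi$ satisfies
\begin{equation}\label{eq:tame}
\|\mathcal N(\xi)-\mathcal N(\tilde\xi)\|_Z\lesssim
(\|\xi\|_F+\|\tilde\xi\|_F)\|\xi-\tilde\xi\|_E .
\end{equation}
\end{lemma}

\begin{proof}
We expand \eqref{eq:change} in powers of $(q-1,r-1)$, and write
$(\tS-S)/S=\sum_{k\ge1}T_k$. We claim that the symmetric $k$-linear forms
$T_k$ satisfy
\begin{equation}\label{eq:multi}
\|T_k(f_1,\dots,f_k)\|_{\cX^1}\le C^k\|f_1\|_{\cX^2}
\prod_{i\ge2}\|f_i\|_{M^2_0}.
\end{equation}
Under $\cJ$, write each factor $f_i(y)$, $f_i(z)$ or $\bar f_i$ as
$f_i(x)+\Delta_i$, and expand the product. The terms without any
$\Delta_i$ cancel. Since \eqref{eq:change} is symmetric in $q(y)$ and
$q(z)$, the terms with one $\Delta_i$ add up to products of $\cD f_i$ or
$\cD_1f_i$ with the other functions. They are covered by
Lemma~\ref{lem:structure}. For $\rho\le1$, the terms with at least two
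factors $\Delta_i$ are $O(\rho^{5/4})$ together with their
$s$-derivatives, by \eqref{eq:Delta}. For $\rho\ge1$ they are estimated as
in Lemma~\ref{lem:structure}. Their contribution to $|T_k|_{1,j}$ is thus
at most $C^k\langle f_1\rangle_{2,j}\prod_{i\ge2}\|f_i\|_{M^2_0}$. This
proves \eqref{eq:multi}.

By \eqref{eq:norms}, the linear map $\xi\mapsto(q-1,r-1)$ is bounded from
$F$ to $M^2_b\subset M^2_0$ and from $E$ to $H^2_{b-\kappa}$. The other
operations in \eqref{eq:xi} are \eqref{eq:omega} and pointwise products.
So $\cG$ is a power series whose $k$-linear terms have norm at most $C^k$,
both from $F^k$ to $Y$ and from $E\times F^{k-1}$ to $Z$. This gives
analyticity and \eqref{eq:tame}, once $D\cG(0)$ is identified.

Let $\xi_1=(1-\chi)\xi$ and $\xi_2=\chi\xi$. Then $r-1=\xi_1'$ and
$q-1=-\xi_2'-\xi_2U'/U$. By \eqref{eq:euler}, the linear part of $\tS-S$
is
\[
-3B\xi_1'-2\Sigma[U,(U\xi_2)']=-3B\xi'-\xi_2S' .
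\]
Since $\omega S'=-V$, we obtain
\begin{align*}
D\cG(0)\xi={}&-\beta\xi_1-\gamma\Gamma\Big(\xi'+\xi_2\frac{U'}U\Big)
-\gamma\xi_2-(n-1)V\xi_1'\\
&-(n-2)V\Big(\xi_2'+\xi_2\frac{U'}U\Big)-L_0\xi+\omega(\xi_2S')' .
\end{align*}
For $x\ne0$ we have
$\omega(\xi_2S')'=-V\xi_2'-V'\xi_2+(n-2)V\xi_2U'/U$ and
$V'=\beta-\gamma-\gamma\Gamma U'/U$. Substituting, and using
$W=(n-1)V+\gamma\Gamma$, we get $-\beta\xi-W\xi'-L_0\xi$.
\end{proof}

\subsection{The operator $B$}

For real $\phi,\eta\in C_c^\infty(-1,1)$, Fubini's theorem applied to the
truncated integrals gives
\begin{equation}\label{eq:form}
\int\phi\,B\eta\,dx=\int S\phi\eta\,dx+\cE(\phi,\eta),
\end{equation}
where
\[
\cE(\phi,\eta)=\frac2\pi\iint_{y<z}\frac{U(y)U(z)}{(z-y)^2}
\big(\overline{\phi\eta}-\bar\phi\,\bar\eta\big)\,dy\,dz .
\]
The variance $\overline{\eta^2}-\bar\eta^2$ lies between $0$ and
$(z-y)\int_y^z\eta'^2$. Hence
$0\le\cE(\eta,\eta)\lesssim\int\eta'^2dx$. By density,
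$\int\eta B\eta\ge\int S\eta^2\asymp\|\eta\|^2_{H^0_{-\mu}}$ for all
$\eta\in H^2_{-\mu}$.

\begin{lemma}[Maximum principle]\label{lem:max}
For real $\eta\in M^2_0$,
\[
\|\eta\|_\infty\le\|S^{-1}B\eta\|_\infty,\qquad
\|d^{-b}\eta\|_\infty\lesssim\|d^{-b}S^{-1}B\eta\|_\infty .
\]
\end{lemma}

\begin{proof}
We first build a barrier in the case $K>0$, where $0<b<1$. Let $B_e$ and
$\cD_e$ be the operators associated with $U_e$. Since
$\bar d=1-\frac13(y^2+yz+z^2)$,
\[
B_ed=\Sigma[U_e]-\tfrac23\Sigma[U_e,x^2U_e]-\tfrac13\Sigma[xU_e].
\]
By Lemma~\ref{lem:stress} and \eqref{eq:cheb}, the derivative of this
function is $-\frac83xU_e$. It vanishes at $\pm1$ by
Lemma~\ref{lem:structure}, whose proof applies to $U_e$. Thus
$B_ed=\frac89d^{3/2}\ge0$. By concavity,
$\cD_ed^b\ge bd^{b-1}\cD_ed$, and so $B_ed^b\ge(1-b)S_ed^b$. As $A$ has a
positive limit, \eqref{eq:J} and dominated convergence show that
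$d^{-b}(Bd^b-A^2B_ed^b)\to0$ at $\pm1$. Hence there are $c\in(0,1)$ and
$d_*>0$ such that $Bd^b\ge cSd^b$ where $d\le d_*$.

Let either $\phi=1$ and $c=1$, or $K>0$ and $\phi=\min(d,d_*)^b$. It is
enough to show that $B\eta\le cS\phi$ implies $\eta\le\phi$. Suppose that
$a=\sup(\eta-\phi)>0$. Given $\epsilon>0$, we can add to $\eta$ a
translate $\eta_\epsilon$ of $\epsilon$ times a fixed bump function, so
that $\eta+\eta_\epsilon-\phi$ attains its supremum, at some point $s_*$.
Let $\phi_*\ge\phi$ be that one of the functions $1$, $d^b$, $d_*^b$ which
defines $\phi$ at $s_*$. Then $\eta+\eta_\epsilon-\phi_*$ is also maximal
at $s_*$, and at this point
\[
aS\le B(\eta+\eta_\epsilon-\phi_*)\le B\eta_\epsilon\le C\epsilon S .
\]
This is a contradiction for small $\epsilon$.
\end{proof}

\begin{proposition}\label{prop:B}
The operator $S^{-1}B$ is an isomorphism from $M^2_b$ to $M^1_b$ and from
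$H^2_{b-\kappa}$ to $H^1_{b-\kappa}$.
\end{proposition}

\begin{proof}
We apply $\|f\|_{H^2}\lesssim\|\Lambda_0f\|_{H^1}+\|f\|_{H^1}$ to a cutoff
of $\eta$. With \eqref{eq:rem}, the bound on $[\Lambda_0,\phi]$ and
interpolation, we get, for every $\epsilon>0$,
\[
|\eta|_{2,j}\le C\langle S^{-1}B\eta\rangle_{1,j}
+\epsilon\langle\eta\rangle_{2,j}+C_\epsilon\langle\eta\rangle_{0,j}.
\]
If $\eta\in M^2_0$ and $\epsilon$ is small, this inequality can be
iterated. It gives
\begin{equation}\label{eq:elliptic}
\|\eta\|_{\cX^2}\lesssim\|S^{-1}B\eta\|_{\cX^1}+\|\eta\|_{\cX^0}
\end{equation}
whenever the right side is finite. By Lemma~\ref{lem:max},
$\|\eta\|_{M^2_0}\lesssim\|S^{-1}B\eta\|_{M^1_0}$. The same argument
applies, uniformly, to all convex combinations of $S^{-1}B$ and
$1+(-\pa_s^2)^{1/2}$. The latter operator maps $M^2_0$ onto $M^1_0$,
because the kernel of its inverse is smooth away from $0$ and is
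$O(s^{-2})$ at infinity, together with its derivatives. By the method of
continuity, $S^{-1}B\colon M^2_0\to M^1_0$ is an isomorphism. The
statement for $M_b$ now follows from Lemma~\ref{lem:max} and
\eqref{eq:elliptic}.

Let $f\in H^1$ be supported in $(i-1,i+1)$, and let
$\eta\in M^2_b\subset H^2_{-\mu}$ solve $B\eta=Sf$. Then
$\int S\eta^2\le\int Sf^2$. Using \eqref{eq:elliptic} in $H_{-\mu}$ and
the bound in $M_b$, we find
\[
|\eta|_{2,j}\lesssim\min\big\{(d_j/d_i)^b,(d_j/d_i)^{-\mu}\big\}|f|_{1,i}.
\]
Since $-\mu<b-\kappa<b$, a partition of unity and Schur's test give a
bounded right inverse from $H^1_{b-\kappa}$ to $H^2_{b-\kappa}$.
Injectivity follows from $\int\eta B\eta\ge\int S\eta^2$.
\end{proof}

Let $N_0=\{0\}$ if $\gamma>0$, and let $N_0$ be the space of constants if
$\gamma=0$. Note that $L$ vanishes on $N_0$.

\begin{lemma}\label{lem:fredholm}
The operator $L_0\colon E\to Z$ is Fredholm of index $0$, with kernel
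$N_0$. For every $\lambda\in\C$, $\lambda+L\colon F\to Y$ is Fredholm of
index $0$.
\end{lemma}

\begin{proof}
We have $S\cdot M^1_b=M^1_{2\kappa}$ and
$S\cdot H^1_{b-\kappa}=H^1_\kappa$, with $\kappa>0$. Integrating from
$\pm1$, we see that the maps \eqref{eq:omega} are isomorphisms onto the
hyperplanes $\{\langle f,1\rangle=0\}$ of $Y$ and $Z$. By
Proposition~\ref{prop:B}, $L_0$ is an isomorphism from the hyperplane
$\{\xi(0)=0\}$ of $F$ or $E$ onto the corresponding one. So it has index
$0$ in both settings. If $L_0\xi=0$, then $B\xi'=0$ on both sides of $0$,
and hence $c_*\xi(0)=0$. In either case $\xi'\in H^2_{b-\kappa}$. So
$\xi'=0$ and $\xi\in N_0$.

If $K>0$, then $b>0$, and $\lambda+W\pa_x$ is compact from $F$ to $Y$. Let
$K=0$. Since $W/V\to n-1<3$ at $\pm1$, there are $x_0,c\in(0,1)$ with
$|W|\le3c|V|$ for $|x|>x_0$. Up to a compact operator, $\lambda+L$ equals
$L_0+T$, where $T=\mathbf1_{|x|>x_0}W\pa_x$. Let $\xi\in F$ be real with
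$\xi(0)=0$, and let $f=(L_0+\theta T)\xi$, where $\theta\in[0,1]$.
Integrating $f/\omega$ from the nearest tip and using \eqref{eq:S}, we get
\[
|B\xi'|\le\big(C\|f\|_Y+c\|\xi'\|_\infty\big)S .
\]
Lemma~\ref{lem:max} gives $(1-c)\|\xi'\|_\infty\le C\|f\|_Y$. Therefore
$\|\xi\|_F\lesssim\|L_0\xi\|_Y\lesssim\|f\|_Y$. All the operators
$L_0+\theta T$ are thus semi-Fredholm, and so they have the same index.
\end{proof}

\subsection{The coercivity estimate}

\begin{proposition}\label{prop:coercive}
The operator $L_0$ is symmetric and nonnegative in $Z$. With $\sigma$ as
in \eqref{eq:pointwise}, we have
\[
\Re\langle L\xi,L_0\xi\rangle\ge\sigma\langle L_0\xi,L_0\xi\rangle
\qquad\text{for all }\xi\in E .
\]
\end{proposition}

\begin{proof}
By density we may assume that $\xi$ is real and
$(\xi^0)'\in C_c^\infty(-1,1)$. Let $\eta=\xi'$. By
Lemma~\ref{lem:profile}-3), $\eta$ is compactly supported and smooth away
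from $0$, and both $\eta$ and $x\eta'$ belong to $H^1$. The truncated
integrals defining $\cD\eta(x)$ are $O(|x|^{-1/2})$ near $0$, uniformly in
the truncation. To see this, use $\eta\in C^{1/2}$ for $z-y>|x|/2$, and
$\|\eta''\|_{L^2(x/2,3x/2)}\lesssim|x|^{-1/2}$ for $z-y<|x|/2$. Hence
\eqref{eq:form} holds for this $\eta$ and all compactly supported
$\phi\in H^1$.

If $\tilde\xi$ is another such function, we integrate by parts on $(-1,0)$
and $(0,1)$, and get
\[
\langle L_0\xi,\tilde\xi\rangle=3\int S\xi'\tilde\xi'
+3\cE(\xi',\tilde\xi')+c_*\xi(0)\tilde\xi(0).
\]
This proves the first assertion. In the same way, since $x\eta$ vanishes
at $0$,
\[
\tfrac13\langle x\eta,L_0\xi\rangle=\int(x\eta)'B\eta
=\frac12\int(S-xS')\eta^2+\cE(\eta,\eta)+\cE(x\eta',\eta).
\]
We claim that the last term is nonnegative. Extend $\eta$ by zero and let
$\eta_a(x)=\eta(ax)$. A change of variables gives
\[
\cE(\eta_a,\eta_a)=\frac2\pi\iint_{y<z}\frac{U(y/a)U(z/a)}{(z-y)^2}
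\big(\overline{\eta^2}-\bar\eta^2\big)\,dy\,dz .
\]
Since $U$ is non-increasing in $|x|$, this is a non-decreasing function of
$a$. The map $a\mapsto\eta_a$ is differentiable in $H^1$, so the
derivative at $a=1$ is $2\cE(x\eta',\eta)$. This proves the claim. As
$xS'\le0$, we conclude that
\[
\langle x\eta,L_0\xi\rangle\ge\frac32\int S\eta^2 .
\]
Finally, by \eqref{eq:L} and Young's inequality,
\begin{align*}
\langle L\xi,L_0\xi\rangle&=\langle L_0\xi,L_0\xi\rangle
+(n-1)\beta\langle x\eta,L_0\xi\rangle
+n\gamma\langle\Gamma\eta,L_0\xi\rangle\\
&\ge\sigma\langle L_0\xi,L_0\xi\rangle+\int\Big(\frac32(n-1)\beta S-
\frac{n^2\gamma^2\Gamma^2}{4(1-\sigma)\omega}\Big)\eta^2 .
\end{align*}
The last integral is nonnegative by \eqref{eq:pointwise}.
\end{proof}

\subsection{Application: solving the linear problem}

\begin{proposition}\label{prop:resolvent}
There is $\delta\in(0,\beta)$ such that
$\lambda+L\colon F/N_0\to Y/N_0$ is an isomorphism for
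$\Re\lambda\ge-\delta$. For $\Re\lambda\ge0$ and $|\lambda|\ge\beta$,
$\lambda+L$ is an isomorphism from $E$ to $Z$ and from $F$ to $Y$, and
\begin{align}
|\lambda|\,\|\xi\|_Z+\|\xi\|_E&\lesssim\|(\lambda+L)\xi\|_Z,
\label{eq:resZ}\\
|\lambda|\,\|\xi\|_Y+\|\xi\|_F&\lesssim\|(\lambda+L)\xi\|_Y .
\label{eq:resY}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: invertibility.} By Lemma~\ref{lem:fredholm} and symmetry,
$L_0$ is an isomorphism from $E\cap N_0^\perp$ onto $N_0^\perp\subset Z$.
In particular $0\le\langle\xi,L_0\xi\rangle\lesssim\|L_0\xi\|_Z^2$. By
Proposition~\ref{prop:coercive}, if $\delta$ is small and
$\Re\lambda\ge-\delta$, the form
$\langle(\lambda+L)\xi,L_0\tilde\xi\rangle$ is coercive on
$E\cap N_0^\perp$, uniformly in $\lambda$. By the Lax--Milgram lemma, for
each $f\in Z$ there is a unique $\xi\in E\cap N_0^\perp$ with
$(\lambda+L)\xi-f\in N_0$, and $\|\xi\|_E\lesssim\|f\|_Z$. This element of
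$N_0$ is the projection of $L\xi-f$, so it is $O(\|f\|_Z)$. For
$\lambda\ne0$ we remove it by adding a constant to $\xi$. The equation
then bounds $\lambda\xi$, and \eqref{eq:resZ} follows. Since $F\subset E$,
the assertions on invertibility from $F$ to $Y$ follow from injectivity
and Lemma~\ref{lem:fredholm}.

\emph{Step 2: decomposition.} It remains to show that
$\|(\lambda+L)^{-1}\|_{Y\to Y}\lesssim|\lambda|^{-1}$ for large
$|\lambda|$. Let $\vartheta_j=(|\lambda|d_j^{1+b})^{-1}$. Fix a small
$\vartheta>0$, assume $|\lambda|>1/\vartheta$, and let $I$ be the first
index $i\ge0$ with $\vartheta_i>\vartheta$. Given $f$ with $\|f\|_Y=1$,
we set
\[
f_i=f\mathbf1_{i\le|s|<i+1}\quad(0\le i<I),\qquad
f_I=f\mathbf1_{|s|\ge I}.
\]
Let $\xi_i=(\lambda+L)^{-1}f_i\in F$ and $\eta_i=(\xi_i^0)'$. As
$\|f_i\|_Z\lesssim d_i^\kappa$, \eqref{eq:resZ} gives
\begin{equation}\label{eq:local}
|\lambda|\,|\xi_i|_{0,j}+d_j^{-b}|\eta_i|_{2,j}\lesssim(d_i/d_j)^\kappa,
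\qquad|\xi_i(0)|\lesssim|\lambda|^{-1/2}d_i^\kappa ,
\end{equation}
the last bound by interpolation. We consider the approximate solution
\[
\xi=\xi_I+\sum_{i<I}\psi_i\xi_i .
\]
Only the indices $i\ge|j|-3$ contribute to the norm $|\cdot|_{0,j}$ of the
sum. So by \eqref{eq:local} the sum is $O(|\lambda|^{-1})$ in $Y$. Also
$|\xi_I|_{0,j}\lesssim|\lambda|^{-1}$ for $|j|\le I$. On each component of
$\{|s|\ge I\}$, the oscillation of $\xi_I$ is at most
$C\sum_{j\ge I}d_j^{1+b}(d_I/d_j)^\kappa\lesssim d_I^{1+b}
\le(\vartheta|\lambda|)^{-1}$. Therefore
\begin{equation}\label{eq:approx}
\|\xi\|_Y\le C_\vartheta|\lambda|^{-1},\qquad
(\lambda+L)\xi=f+\sum_{i<I}[L,\psi_i]\xi_i .
\end{equation}

\emph{Step 3: the commutators.} Let $i<I$. If $\vartheta_j\le1$, then
\eqref{eq:local} and $\pa_s\xi_i^0=d\,\eta_i$ give
\[
\vartheta_j^{-1/2}|\xi_i^0|_{0,j}+|\xi_i^0|_{3,j}\lesssim
d_j^{1+b}(d_i/d_j)^\kappa .
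\]
Interpolating to $H^{11/4}$, we obtain
\begin{equation}\label{eq:gain}
d_j^{-1}|\xi_i^0|_{2,j}+|\eta_i|_{7/4,j}\lesssim
\vartheta_j^{1/24}d_j^b(d_i/d_j)^\kappa
=\vartheta_i^{1/24}d_i^b(d_j/d_i)^\nu,
\end{equation}
where $\nu=b-\kappa-\frac{1+b}{24}\in(-1,1)$. If $\vartheta_j>1$, the
bound on $\eta_i$ in \eqref{eq:gain} follows directly from
\eqref{eq:local}. Since $\psi_i\zeta=\zeta$, we have
\begin{align*}
[L,\psi_i]\xi_i={}&W\psi_i'\xi_i^0-3\omega\big(B(\psi_i'\xi_i^0)\big)'
-3\omega\big([B,\psi_i]\eta_i\big)'\\
&-3\omega\psi_i'B\eta_i+\xi_i(0)(1-\psi_i)L\zeta .
\end{align*}
Each of these five terms is $O(\vartheta_i^{1/24})$ in $Y$. For the first
two, \eqref{eq:gain} gives
$\|\psi_i'\xi_i^0\|_{M^2_b}\lesssim\vartheta_i^{1/24}$. For the third,
\eqref{eq:comm} and \eqref{eq:gain} give the same bound for
$\|S^{-1}[B,\psi_i]\eta_i\|_{M^1_b}$. The fourth is supported where
$||s|-i|\le2$. There $\omega S|\psi_i'|\lesssim d_i^{-b}$, and
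$|S^{-1}B\eta_i|_{0,j}\lesssim\langle\eta_i\rangle_{7/4,j}$ by
\eqref{eq:rem}. For the fifth, $|\xi_i(0)|\lesssim\vartheta_i^{1/2}$.

The $\vartheta_i$ grow geometrically. So the sum in \eqref{eq:approx} is
$O(\vartheta^{1/24})$ in $Y$, and its norm is at most $\frac12$ if
$\vartheta$ is small. Hence
\[
\|(\lambda+L)^{-1}\|_{Y\to Y}\le C_\vartheta|\lambda|^{-1}
+\tfrac12\|(\lambda+L)^{-1}\|_{Y\to Y}.
\]
Together with $\|\xi\|_F\lesssim\|(\beta+L)\xi\|_Y$, this proves
\eqref{eq:resY}.
\end{proof}

\section{Proof of the main result}\label{sec:main}

\subsection{Proof of Proposition~\ref{prop:main}}

For a Banach space $Y$ and $\alpha>0$, let $\cC_\alpha(Y)$ be the space of
functions on $(0,\infty)$ for which
\[
\sup_{\tau>0}e^{\alpha\tau}\Big(\|f(\tau)\|_Y+
\min(\tau,1)^{1/2}[f]_{C^{1/2}([\tau,\tau+1];Y)}\Big)<\infty .
\]
We use maximal H\"older regularity for analytic semigroups, in the
following form \cite[Proposition 2.1.11 and Sections 4.3--4.4]{lunardi}.
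Let $\mathcal A$ be a closed operator in $Y$, with a domain $F$ that need
not be dense. Assume that $\lambda(\lambda+\mathcal A)^{-1}$ is bounded in
some right half-plane, and that the spectrum of $\mathcal A$ lies in
$\{\Re\lambda>\alpha\}$. Then, for $\xi_0\in F$ and $f\in\cC_\alpha(Y)$,
the problem $\pa_\tau\xi+\mathcal A\xi=f$, $\xi|_{\tau=0}=\xi_0$, has a
unique classical solution, continuous in $Y$ at $\tau=0$, and
\begin{equation}\label{eq:maxreg}
\|\xi\|_{\cC_\alpha(F)}+\|\pa_\tau\xi\|_{\cC_\alpha(Y)}\lesssim
\|\xi_0\|_F+\|f\|_{\cC_\alpha(Y)} .
\end{equation}
By Proposition~\ref{prop:resolvent}, this applies to $\mathcal A=\beta+L$.
We can take $\alpha=\beta+\delta$ if $\gamma>0$, and
$\alpha=\frac12(\beta+\delta)<\beta$ if $\gamma=0$.

The map $\mathcal N$ is analytic and vanishes to second order at $0$. So,
in a small ball of $\cC_\alpha(F)$,
\[
\|\mathcal N(\xi)-\mathcal N(\tilde\xi)\|_{\cC_{2\alpha}(Y)}\lesssim
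\big(\|\xi\|_{\cC_\alpha(F)}+\|\tilde\xi\|_{\cC_\alpha(F)}\big)
\|\xi-\tilde\xi\|_{\cC_\alpha(F)} .
\]
By \eqref{eq:maxreg} and the contraction principle, the equation
$\pa_\tau\xi+(\beta+L)\xi=\mathcal N(\xi)$ has a solution with
$\|\xi\|_{\cC_\alpha(F)}\lesssim\|\xi_0\|_F$. For $\gamma>0$ this is the
desired decay.

For $\gamma=0$, we have $\mathcal N(\xi)\in\cC_{\beta+\delta}(Y)$. We
apply \eqref{eq:maxreg} in $Y/N_0$, with the exponent $\beta+\delta$. It
shows that $\xi$ decays at this rate in $F/N_0$. Consequently
\[
\pa_\tau(e^{\beta\tau}\xi)=e^{\beta\tau}(\mathcal N(\xi)-L\xi)
=O(e^{-\delta\tau}\|\xi_0\|_F)\quad\text{in }Y .
\]
So $e^{\beta\tau}\xi$ converges in $Y$, at the rate $e^{-\delta\tau}$, to
a limit which must be a constant $x_\infty$. The decay in $F$ follows from
$\|\cdot\|_F\lesssim\|\cdot\|_{F/N_0}+\|\cdot\|_Y$.

Locally in $\tau>0$, the second differences of $\xi$ with step $k$ are
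$O(k^{3/2})$ in $Y$ and $O(k^{1/2})$ in $F$. As $F\subset M^2_0$, we have
$\|\cdot\|_\infty\lesssim\|\cdot\|_Y^{3/4}\|\cdot\|_F^{1/4}$. The second
differences are therefore $O(k^{5/4})$ in $C[-1,1]$, which implies
$\xi\in C^1((0,\infty);C[-1,1])$.

Finally, by \eqref{eq:resZ} and Plancherel's theorem, $\beta+L$ has
maximal $L^2$ regularity in the Hilbert space $Z$. For two solutions as in
the statement, this gives
\[
\|\xi-\tilde\xi\|_{L^2(0,T;E)}\lesssim
\|\mathcal N(\xi)-\mathcal N(\tilde\xi)\|_{L^2(0,T;Z)},
\]
uniformly in $T<\infty$. By \eqref{eq:tame}, $\xi=\tilde\xi$ if the ball
is small enough. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

By Lemma~\ref{lem:chart}, $u_0=w_{\xi_0}$ with $\|\xi_0\|_F\lesssim\eps$.
Let $\xi$ be given by Proposition~\ref{prop:main}, and set
\[
u(t,x)=t^{\gamma-\beta}w_{\xi(\log t)}(t^{-\beta}x),\qquad
\ell_\pm(t)=t^\beta\big(\pm1+\xi(\log t,\pm1)\big).
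\]
The function $\xi$ is bounded in $F$ and continuous in $Y$ up to $\tau=0$.
It is therefore continuous with values in
$C[-1,1]\cap C^1_{loc}(-1,1)$, and $u$ is continuous up to $t=1$. For
$\tau>0$, $\xi$ is $C^1$ in $(\tau,x)$. The computation leading to
\eqref{eq:xi} is then classical, and it gives \eqref{eq:int}.

The rescaled fluid velocity is equal to the left side of \eqref{eq:xi}. It
is thus continuous up to $x=\pm1$, where it takes the value
$\pa_\tau\xi+\beta X=t^{1-\beta}\dot\ell_\pm(t)$. In the original
variables, the velocity tends to $\dot\ell_\pm(t)$ and the flux tends to
zero. Moreover
$|\pa_\tau\xi(\tau,\pm1)|\lesssim\|\pa_\tau\xi\|_Y\lesssim\eps$, so that
$\pm\dot\ell_\pm>0$. If $K>0$, then $r\to1$ at $\pm1$ because $b>0$, and
$\gamma=\frac32\beta$. This gives the second condition in \eqref{eq:bc}.
If $K=0$, that condition holds because $u\asymp|x-\ell_\pm|^{2/n}$.

Thus $u$ is a solution, and (ii) follows from Proposition~\ref{prop:main}
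and Lemma~\ref{lem:chart}. The law \eqref{eq:tip} follows by scaling from
Lemma~\ref{lem:tip} in Appendix~\ref{app:tip}.

Let now $\tilde u$ be a solution on $[1,T)$ with the same initial value
and $[\tilde w(t)]\le\eps_1$. Define $\tilde\xi$ by \eqref{eq:mass}. By
Lemma~\ref{lem:chart}, $\|\tilde\xi\|_F\lesssim\eps_1$. By the implicit
function theorem, $\tilde\xi$ is continuous for $\tau\ge0$ and $C^1$ for
$\tau>0$, in $|x|<1$. So it solves \eqref{eq:xi}, and
$\pa_\tau\tilde\xi=\cG(\tilde\xi)$ is bounded in $Y\subset Z$. If $\eps_1$
is small, Proposition~\ref{prop:main} gives $\tilde\xi=\xi$. It remains to
choose $\eps_0$ small compared with $\eps_1$. \qed

\appendix

\section{Some technical results}

\subsection{Existence of profiles}\label{app:exist}

The scaling $u\mapsto a^{3/n}u(t,x/a)$ leaves $Km^{-p}$ invariant, where
$p=\frac{6-n}{2n+6}\in(0,1)$. So it is enough to solve \eqref{eq:profile}
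with $K/\sqrt2$ replaced by $k(\int U)^p$, for a given $k\ge0$. We adapt
the fixed point argument of \cite{im2}.

For $\epsilon\in(0,1)$, consider the convex set of continuous even
functions, non-increasing on $[0,1]$, with
$\epsilon\sqrt d\le U\le R\sqrt d$. On this set $|V|\le\beta+\gamma$. By
\eqref{eq:IM} with $a=\frac{1-n}2$, the map
\[
U\mapsto\Big(\epsilon+k\Big(\int U\Big)^p\Big)\sqrt d
+2\int_0^1g(\cdot,z)V(z)U(z)^{1-n}\,dz
\]
is continuous and compact in $C[-1,1]$. It preserves the set when $R$ is
large, since $p<1$. Schauder's theorem gives a fixed point $U_\epsilon$.
As in Lemma~\ref{lem:profile}, $U_\epsilon\gtrsim d^{2/n}$, uniformly in
$\epsilon$. By \eqref{eq:IM} with $a=\frac2n-2$, and again because $p<1$,
the $U_\epsilon$ are bounded and equicontinuous. We let $\epsilon\to0$
along a subsequence. Dominated convergence applies, since
$|g(x,z)|\le\sqrt{d(z)}$ and $\frac2n-\frac32>-1$.

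\subsection{Proof of Lemma~\ref{lem:chart}}\label{app:chart}

Let $\epsilon$ denote $\|\xi\|_F$ in the first assertion and $[w]$ in the
second, and let $v=w\circ\Psi/U-1$. The identity $\int w_\xi=m$ is clear.
The left side of \eqref{eq:mass} is increasing in $\xi$, strictly so near
a solution, and hence \eqref{eq:mass} determines $\xi(x)$ for $|x|<1$. We
use the norm \eqref{eq:norms}, and treat three regions.

On $[-\frac14,\frac14]$ we have $U\xi=\cM_U-\cM_w$ and $Uv=-(U\xi)'$. Also
$\|\cM_U-\cM_w\|_\infty\lesssim\epsilon$. Both estimates follow.

On compact subsets of $(-1,1)\setminus\{0\}$, $U$ is smooth and positive.
The bound on $v$ in $H^2$ follows from $w=(qU/r)\circ X^{-1}$ and the
chain rule. Conversely, by the implicit function theorem, \eqref{eq:mass}
reads $\xi=\Phi\big(x,(\cM_U-\cM_w)(X)\big)$, with $\Phi$ smooth and
$\Phi(x,0)=0$. Since $\cM_U-\cM_w=O(\epsilon)$ in $H^3$ on these sets,
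three differentiations give $\xi=O(\epsilon)$ in $H^3$.

Near $x=1$, we have $q=1$ and $\Psi$ is a translation. Write
$\Psi^{-1}(X(\tanh s))=\tanh(s+\phi(s))$. In the variable $s$,
\begin{equation}\label{eq:phi}
r=(1+\pa_s\phi)\frac{d(s+\phi)}{d(s)},\qquad
(1+\pa_s\phi)\big(1+v(s+\phi)\big)=\frac{(dU)(s)}{(dU)(s+\phi)} .
\end{equation}
Integrating from the tip, either of the bounds $|r-1|\lesssim\epsilon d^b$
and $|v|\lesssim\epsilon d^b$ implies $|\phi|\lesssim\epsilon d^b$. All
derivatives of $\log d$ and $\log U$ are bounded for $s\ge1$. So, if one
of $r-1$ and $v$ is $O(\epsilon)$ in $M^2_b$ near the tip, the
corresponding identity in \eqref{eq:phi} gives $\phi=O(\epsilon)$ in
$M^3_b$. The other identity then gives the bound on the other function.
The tip $x=-1$ is treated in the same way. \qed

\section{Boundary behavior in the zero toughness case}\label{app:tip}

\begin{lemma}\label{lem:tip}
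Let $K=0$, let $\int w=m$, and let $[w]$ be small. If
$-w^{n-1}(\Lambda w)'\to v_0>0$ at the right tip $a_+$, then
$w(x)\sim(v_0/c_n)^{1/n}(a_+-x)^{2/n}$. The symmetric statement holds at
$a_-$.
\end{lemma}

\begin{proof}
We compare $w$ with $U_*=kd_+^\mu$, where $\mu=2/n$ and $k$ is chosen so
that $\int U_*=m$. A star denotes the objects associated with $U_*$. The
bounds \eqref{eq:Theta} and the identity \eqref{eq:SA} hold for them.
Recall that $\Lambda x_+^\mu=\mu\cot(\pi\mu)x^{\mu-1}$ for $x>0$.
Rescaling at the tip, we deduce that
\[
-U_*^{n-1}(\Lambda U_*)'\to v_*:=c_n(2^\mu k)^n\quad\text{as }x\to1 .
\]
By \eqref{eq:SA}, $S_*=O(A_*^2)\to0$. Hence
$S_*\sim v_*\int_x^1U_*^{2-n}\asymp A_*^2$.

Let $X$ be the increasing map with $w(X)X'=U_*$, and let $r=X'$. The
function $w\circ\Psi/U_*$ belongs to $M^2_0$ and is bounded below. So
\eqref{eq:phi} holds for $U_*$ with a bounded $\phi$, and it shows that
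$r\in M^2_0$ and $r\asymp1$. Let $r_-\le r_+$ be the lower and upper
limits of $r$ at $1$. By \eqref{eq:change},
\begin{equation}\label{eq:tipstress}
\tS=r^{-3}S_*+\cJ_*\big[r(x)^{-3}-\bar r^{\,-3}\big].
\end{equation}
In the representation \eqref{eq:J} of the last term, the integral in
$\theta$ is $O(\min(\rho^{3/2},1))$, uniformly in $s$. Thus $\tS\to0$ at
$1$. By Lemma~\ref{lem:stress},
$\tS'=-(v_0+o(1))\,r^{n-1}U_*^{2-n}$. All limit points of $\tS/S_*$
therefore lie between $\frac{v_0}{v_*}r_-^{n-1}$ and
$\frac{v_0}{v_*}r_+^{n-1}$.

Take $s_i\to\infty$ with $r(s_i)\to r_+$. For fixed $(\theta,\rho)$ we
have $\limsup_i\,(r(s_i)^{-3}-\bar r^{\,-3})\le0$. By
\eqref{eq:tipstress} and Fatou's lemma,
$\limsup_i(\tS/S_*)(s_i)\le r_+^{-3}$. The same argument applies to $r_-$,
and we get
\[
r_+^3r_-^{n-1}\le\frac{v_*}{v_0}\le r_-^3r_+^{n-1}.
\]
Since $n-1<3$, this forces $r_+=r_-=(v_*/v_0)^{1/(n+2)}$. Consequently
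$w\sim2^\mu k\,r_+^{-1-\mu}(a_+-x)^\mu$. The $n$-th power of this
coefficient is $(2^\mu k)^nv_0/v_*=v_0/c_n$.
\end{proof}

\end{document}
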